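\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{corollary*}{Corollary}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{Hyperbolic rank rigidity without pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete Riemannian manifold of finite volume with $\sec \geq -1$, higher hyperbolic rank and no conjugate points is locally symmetric. In particular, hyperbolic rank rigidity with a lower curvature bound holds in nonpositive curvature, in every dimension and without pinching. In dimensions at most five the assumption on conjugate points is not needed. The proof constructs a local reduction of the holonomy.
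\end{abstract}

\maketitle

\section*{Introduction}

Rank rigidity theorems characterize symmetric spaces by the presence of an extremal sectional curvature along every geodesic. Ballmann \cite{Ballmann} and Burns-Spatzier \cite{BurnsSpatzier} proved the first general result of this kind, for manifolds of nonpositive curvature. Shankar-Spatzier-Wilking \cite{SSW} obtained a spherical version for manifolds with $\sec \leq 1$.

A complete Riemannian manifold has {\em higher hyperbolic rank} if along every unit speed geodesic $\gamma$ there is a nontrivial normal Jacobi field $J$ with
\begin{align*}
\sec ( \dot{\gamma}(t), J(t) ) = -1 \quad \text{ for all } t \geq 0 \text{ with } J(t) \neq 0.
\end{align*}
Hamenst\"adt \cite{Hamenstaedt} proved that closed manifolds with $\sec \leq -1$ and higher hyperbolic rank are locally symmetric.

The real, complex, quaternionic and octonionic hyperbolic spaces also have higher hyperbolic rank if their minimal curvature is normalized to be $-1$. Constantine \cite{Constantine} studied the corresponding rigidity problem for closed manifolds of Euclidean rank one with $-1 \leq \sec \leq 0$. He showed that the curvature is constant if the dimension is odd or the metric is sufficiently pinched, and in \cite[Section 7]{Constantine} he raised the problem of proving local symmetry in even dimensions without pinching. His method relies on ergodicity of the $2$-frame flow. Ergodicity is now known for strictly quarter pinched metrics, see Ceki\'c-Lefeuvre-Moroianu-Semmelmann \cite{CLMS} and Zhang-Zhang \cite{ZhangZhang}, but it fails for complex hyperbolic manifolds.

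Connell-Nguyen-Spatzier \cite{CNS} proved local symmetry for closed manifolds with $-1 \leq \sec \leq -\frac{1}{4}$, and conjectured that $\sec \geq -1$ suffices. In dimension three, rigidity is due to Lin \cite{Lin}. \vspace{2mm}

In this paper we remove the pinching condition. Manifolds are connected and of dimension $n \geq 2$.

\begin{maintheorem}
\label{MainTheorem}
Let $(M,g)$ be a complete Riemannian manifold of finite volume with $\sec \geq -1$ and higher hyperbolic rank. If $(M,g)$ has no conjugate points, then it is a locally symmetric space of negative curvature.
\end{maintheorem}

This solves Constantine's problem.

\begin{corollary*}
A complete manifold of finite volume with $-1 \leq \sec \leq 0$ and higher hyperbolic rank is a quotient of a real, complex or quaternionic hyperbolic space or of the octonionic hyperbolic plane.
\end{corollary*}

In low dimensions we obtain the full conjecture of Connell-Nguyen-Spatzier.

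\begin{maintheorem}
\label{MainTheoremLowDimensions}
Let $(M,g)$ be a complete Riemannian manifold of finite volume and dimension $n \leq 5$. If $\sec \geq -1$ and $(M,g)$ has higher hyperbolic rank, then $(M,g)$ is real hyperbolic, or $n=4$ and $(M,g)$ is complex hyperbolic.
\end{maintheorem}

The metric $dt^2 + e^{2t} g_{S^{n-1}}$ on $\R \times S^{n-1}$, $n \geq 3$, shows that the volume assumption cannot be dropped from Theorem \ref{MainTheoremLowDimensions}. It has $\sec \geq -1$ and every geodesic lies in a totally geodesic hyperbolic plane, cf. Lin-Schmidt \cite{LinSchmidt}. We do not settle the conjecture for manifolds of dimension $n \geq 6$ which have conjugate points. The absence of conjugate points enters only through lemma \ref{Growth}. \vspace{2mm}

The last step of the proof is in the spirit of the work of Nienhaus-Petersen-Wink-Wylie \cite{NPWW} on holonomy and the curvature operator of the second kind. They observed that a parallel form which exists only locally already imposes a pointwise identity on the curvature tensor, and that this identity is as useful in negative as in positive curvature. We construct a locally defined parallel object from the rank condition and then use the resulting identity to prove local symmetry.

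The object is a cone in the complexified tangent space. It consists of vectors $z = v + iw$ such that $w$ extends to a parallel field which makes curvature $-1$ with the geodesic through $v$. By construction, this cone is parallel at $z$ only in the directions $z$ and $\bar{z}$. The main point is that the cone is a complex submanifold. Consequently $z$ and $\bar z$ can be varied independently, and this produces enough directions to show that the cone is parallel. On complex hyperbolic space it is the space of $(0,1)$-vectors.

Several ingredients have predecessors. Lemma \ref{Distribution} is essentially contained in \cite{CNS}. Distributions on tangent spheres defined by extremal curvature are central in \cite{CNS} and in the work of Schmidt-Shankar-Spatzier \cite{SSS}. Great circle fibrations are studied through submanifolds of the Grassmannian of oriented planes by Gluck-Warner \cite{GluckWarner} and McKay \cite{McKay}. Comparing the weight of an invariant tensor with the growth of the flow is a familiar technique for Anosov flows, see for example \cite{BFL}. \vspace{2mm}

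\textit{Structure.} In section \ref{SectionDistribution} we derive a differential equation for the derivative of the distribution of hyperbolic directions. In section \ref{SectionComplexStructures} we show that this derivative is a complex structure. Section \ref{SectionHolonomy} is local and shows that the cone described above is parallel. Theorems \ref{MainTheorem} and \ref{MainTheoremLowDimensions} are proved in section \ref{SectionProofs}.

\section{The hyperbolic distribution}
\label{SectionDistribution}

Throughout, $(M,g)$ is complete, has finite volume and higher hyperbolic rank, and satisfies $\sec \geq -1$. Let $\gamma_v$ denote the geodesic with initial vector $v$ in the unit tangent bundle $SM$. We call $v$ {\em recurrent} if $\dot\gamma_v(t_j) \to v$ both for a sequence $t_j \to \infty$ and for a sequence $t_j \to - \infty$. By Poincar\'e's theorem, recurrent vectors are dense.

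We use the convention $R(X,Y) = [\nabla_X, \nabla_Y] - \nabla_{[X,Y]}$ and set
\begin{align*}
P(X,Y)Z = R(X,Y)Z + \langle Y,Z \rangle X - \langle X,Z \rangle Y.
\end{align*}
This is an algebraic curvature tensor with nonnegative sectional curvature, so the operators $P_v = P(\cdot,v)v$ are nonnegative. Normal Jacobi fields are the solutions of $\ddot Y = Y - P_{\dot\gamma} Y$. If $P_v w = 0$, then $\langle P_w v, v \rangle = 0$ and hence
\begin{align}
\label{ZeroPlane}
P(v,w)v = P(v,w)w = 0.
\end{align}

For $v \in SM$ let $\E(v)$ be the space of all $w \perp v$ whose parallel translate along $\gamma_v$ lies in $\ker P_{\dot\gamma_v(t)}$ for all $t \in \R$.

\begin{lemma}
\label{Distribution}
We have $\E(v) \neq 0$ for all $v$. The set $\Oo \subset SM$ on which $\dim \E$ is locally constant is open, dense and invariant under the geodesic flow, and $\E$ is a smooth vector bundle over $\Oo$.
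\end{lemma}
\begin{proof}
Let $v$ be recurrent and let $J$ be as in the definition of higher hyperbolic rank. For $t \geq 0$ we have $P_{\dot\gamma}J=0$, and thus $J = e^t w_+ + e^{-t} w_-$ with parallel fields $w_{\pm}$. Hence $J/|J|$ is asymptotic to a parallel unit field $w$. If $\dot\gamma(t_j) \to v$ and $t_j \to \infty$, then every accumulation point of $w(t_j)$ lies in $\E(v)$.

If $v_j \to v$, then limits of vectors in $\E(v_j)$ lie in $\E(v)$. Therefore $\E \neq 0$ everywhere and $\dim \E$ is upper semicontinuous. It follows that $\Oo$ is open and dense, and it is clearly invariant.

Use parallel transport to define $Q_T(v) = \int_{-T}^T P_{\dot\gamma_v(t)} dt$ on $v^{\perp}$. Since the integrand is nonnegative, $\ker Q_T(v)$ decreases to $\E(v)$. For $v \in \Oo$ choose $T$ with $\ker Q_T(v) = \E(v)$. Near $v$ we have $\E \subset \ker Q_T$ and $\dim \ker Q_T \leq \dim \E$. So $\E$ is the kernel of a smooth bundle map of constant rank.
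\end{proof}

For $v \in \Oo$ set
\begin{align*}
r = \dim \E(v), \quad L(v) = \R v \oplus \E(v), \quad \nu = \nu(v) = L(v)^{\perp}.
\end{align*}
The spaces $\E$ and $\nu$ are parallel along geodesics and invariant under $P_v$. Let $\F$ be the manifold of pairs $(v,w)$ with $v \in \Oo$, $w \in \E(v)$ and $|w|=1$. Parallel transport along $\gamma_v$ defines a flow $\Psi_t$ on $\F$, and a dot denotes the covariant derivative along this flow. If $v$ is recurrent, then the orbit of $(v,w)$ returns to a compact subset of $\F$ at arbitrarily large positive and negative times.

Consider a curve $(v_s,w_s)$ in $\F$ through $(v,w)$ whose base point has velocity $X \in T_xM$, and let $\eta = \nabla_s v$. The $\nu$-component of $\nabla_s w$ depends only on $\eta$ and $X$. Thus
\begin{align*}
(\nabla_s w)^{\nu} = \alpha \eta + \beta X
\end{align*}
defines linear maps $\alpha \colon v^{\perp} \to \nu$ and $\beta \colon T_xM \to \nu$ which depend smoothly on $(v,w) \in \F$. Note that $\beta v = 0$, so we may regard $\beta$ as a map on $v^{\perp}$. Define $A \colon v^{\perp} \to \nu$ by $A \eta = (P(v,\eta)w)^{\nu}$.

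\begin{lemma}
\label{Equations}
For a normal Jacobi field $Y$ set $DY = \alpha \dot Y + \beta Y$. Then $\frac{d}{dt} DY = AY$. Moreover,
\begin{align}
\label{FirstODE}
\beta & = - \dot \alpha, \qquad \ddot \alpha = \alpha - \alpha P_v - A, \\
\label{Algebraic}
P_v \alpha \eta & = P(v,\eta)w - 2 P(w,\eta)v \quad \text{ for } \eta \perp v.
\end{align}
\end{lemma}
\begin{proof}
Realize $Y$ by a variation through orbits of $\Psi$. Then $DY = (\nabla_s w)^{\nu}$ and $\nabla_t \nabla_s w = R(\dot\gamma,Y)w$. The $\nu$-component of the last vector is $AY$. Hence
\begin{align*}
(\dot\alpha + \beta) \dot Y + (\dot\beta + \alpha - \alpha P_v) Y = AY.
\end{align*}
The values of $Y$ and $\dot Y$ at a given time are arbitrary, which proves \eqref{FirstODE}.

Differentiating $P(w,v)v=0$ in the vertical direction $\eta$ gives
\begin{align*}
P_v \alpha \eta + P(w,\eta)v + P(w,v)\eta = 0.
\end{align*}
By the Bianchi identity, $P(w,v)\eta = P(w,\eta)v - P(v,\eta)w$.
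\end{proof}

\begin{proposition}
\label{Structure}
The following holds on $\F$.
\begin{enumerate}
\item The maps $\alpha$ and $\beta$ vanish on $\E$. Furthermore, $L(v')=L(v)$ for all unit vectors $v' \in L(v)$ close to $v$.
\item Regard $\alpha$ as an endomorphism of $\nu$ and let $p = P_v|_{\nu}$. Then
\begin{align}
\label{MainODE}
\ddot \alpha = \alpha - \alpha p + \frac{1}{3} p \alpha + \frac{2}{3} \alpha^T p.
\end{align}
\item We have $\tr \alpha = 0$, and $1 + \alpha^2$ is nilpotent.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Let $w'$ be a parallel field in $\E$ along $\gamma_v$ and set $B = \alpha w'$. Polarizing \eqref{ZeroPlane} gives $P(v,w)w' = - P(v,w')w$, and then the Bianchi identity gives $P(w,w')v = 2 P(v,w')w$. So \eqref{Algebraic} reads $P_v B = -3 P(v,w')w$, and \eqref{FirstODE} becomes
\begin{align*}
\ddot B = B + \frac{1}{3} P_v B.
\end{align*}
As $P_v \geq 0$, we obtain $\frac{d^2}{dt^2}|B|^2 \geq 2 |B|^2$. If $v$ is recurrent, then the convex function $|B|^2$ is bounded along sequences tending to $\pm \infty$. Thus it is constant, and hence zero. By density $\alpha|_{\E}=0$ on $\F$, and therefore $\beta|_{\E} = -\dot\alpha|_{\E} = 0$.

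It follows that $L$ is constant along every curve in $\Oo \cap S_xM$ which is tangent to $\E$. In particular, such a curve stays in the $r$-dimensional unit sphere of $L$. The flows of $r$ independent local sections of $\E$ therefore sweep out a neighborhood of $v$ in this sphere.

(b) For $\eta, \zeta \in \nu$ we have $\langle P(w,\eta)v, \zeta \rangle = \langle A \zeta, \eta \rangle$. So on $\nu$ equation \eqref{Algebraic} says $p \alpha = A - 2A^T$. This implies $p\alpha + 2 \alpha^T p = -3A$, and \eqref{MainODE} follows from \eqref{FirstODE}.

(c) The trace of \eqref{MainODE} is $\tr \ddot\alpha = \tr \alpha$. By recurrence, $\tr \alpha = 0$.

According to (a), rotating the pair $(v,w)$ in its plane by an angle $\theta$ defines a local flow on $\F$ which preserves $L$. Apply this flow to a vertical curve with $\nabla_s v = \eta \in \nu$. The resulting two vectors have velocities with $\nu$-components $(\cos\theta + \alpha \sin\theta)\eta$ and $(\alpha \cos\theta - \sin\theta)\eta$. Hence the value of $\alpha$ at the rotated pair satisfies
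\begin{align*}
\alpha_{\theta} (\cos\theta + \alpha \sin\theta) = \alpha \cos\theta - \sin\theta.
\end{align*}
Thus $\partial_{\theta} \alpha = -1 - \alpha^2$ and
\begin{align*}
\partial_{\theta} \tr \alpha^j = - j \tr ( \alpha^{j-1} + \alpha^{j+1} ).
\end{align*}
Starting from $\tr \alpha = 0$, induction shows that all $\tr \alpha^j$ are locally constant and that $\tr ( \alpha^j (1+\alpha^2) ) = 0$ for all $j \geq 0$. So all positive powers of $1 + \alpha^2$ are trace-free.
\end{proof}

\section{Complex structures}
\label{SectionComplexStructures}

In this section we show that $1+\alpha^2$ vanishes. We construct bilinear forms which the geodesic flow scales by $e^{\pm 2t}$ and compare this rate with the growth of Jacobi fields. From now on $\alpha$, $\beta$ and $A$ are regarded as endomorphisms of $\nu$, and $\kappa = \alpha - \alpha^T$.

\begin{lemma}
\label{TwoForm}
If $Y_1, Y_2$ are Jacobi fields with values in $\nu$, then
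\begin{align*}
y = \langle Y_1, DY_2 \rangle - \langle DY_1, Y_2 \rangle
\end{align*}
satisfies $\ddot y = y$.
\end{lemma}
\begin{proof}
Let $\pi \colon \F \to M$ be the projection and consider the $1$-form $\vartheta = \langle w, d\pi( \cdot ) \rangle$ on $\F$. For $\xi \in T\F$ the field $Y = d\pi (d\Psi_t \xi)$ is a Jacobi field and $(\Psi_t^* \vartheta)(\xi) = \langle w, Y \rangle$. Since $w$ is parallel and $R(w,\dot\gamma)\dot\gamma = -w$, we have $\frac{d^2}{dt^2} \Psi_t^* \vartheta = \Psi_t^* \vartheta$. The same equation then holds for $d\vartheta$. As $\nabla$ is torsion-free,
\begin{align*}
d\vartheta(\xi_1,\xi_2) = \langle \nabla_{\xi_1} w, d\pi (\xi_2) \rangle - \langle \nabla_{\xi_2} w, d\pi (\xi_1) \rangle.
\end{align*}
If $\xi_1, \xi_2$ induce $Y_1, Y_2$, it follows that $y = - (\Psi_t^* d\vartheta)(\xi_1,\xi_2)$.
\end{proof}

We recall Green's estimate, see \cite[Lemma 2.8]{Eberlein}. If $\sec \geq -1$, then every symmetric solution of the Riccati equation $\dot U + U^2 + R(\cdot, \dot\gamma)\dot\gamma = 0$ on $\dot\gamma^{\perp}$ which is defined on $(a, \infty)$ satisfies $\| U(t) \| \leq \coth (t-a)$.

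\begin{lemma}
\label{Growth}
Suppose that $(M,g)$ has no conjugate points and let $v \in \Oo$ be recurrent. Then every Jacobi field $Y$ along $\gamma_v$ with values in $\nu$ satisfies $|Y(t)| + |\dot Y(t)| = o(e^{|t|})$ as $t \to \pm \infty$.
\end{lemma}
\begin{proof}
By symmetry it suffices to consider $t \to \infty$. As there are no conjugate points, $Y$ is the sum of two Jacobi fields in $\nu$ which vanish at $t=0$ and $t=-1$, respectively. So we may assume that $Y \neq 0$ and $Y(a)=0$ for some $a$. Then $\dot Y = UY$ for a symmetric solution $U$ of the Riccati equation on $(a,\infty)$. Set $c = \coth(t-a)$ and $u = Y/|Y|$. Green's estimate gives $|\dot Y| \leq c |Y|$ and $0 \leq c - U \leq 2c$. Moreover,
\begin{align*}
\frac{d}{dt} \log \frac{|Y|}{\sinh (t-a)} = - \langle (c-U)u, u \rangle \leq 0.
\end{align*}

Suppose that $|Y|/\sinh(t-a)$ does not tend to zero. Then the right hand side is integrable at infinity. Since $|(c-U)u|^2 \leq 2c \langle (c-U)u,u \rangle$, we find that
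\begin{align*}
\int_{a+1}^{\infty} \frac{|\dot Y - Y|^2}{|Y|^2} \, dt < \infty.
\end{align*}
Choose $t_j \to \infty$ with $\dot\gamma_v(t_j) \to v$. A subsequence of the Jacobi fields $Y(t_j + \cdot)/|Y(t_j)|$ converges to a nonzero Jacobi field $Y_{\infty}$ along $\gamma_v$. It takes values in $\nu$ and satisfies $\dot Y_{\infty} = Y_{\infty}$. Hence $e^{-t} Y_{\infty}$ is parallel and lies in $\ker P_{\dot\gamma}$ for all $t$. This is impossible because $\E \cap \nu = 0$.
\end{proof}

\begin{proposition}
\label{ComplexStructure}
Suppose that $(M,g)$ has no conjugate points or that $n \leq 5$. Then on $\F$
\begin{align}
\label{Integrability}
\alpha^2 = -1 \quad \text{ and } \quad \beta \kappa + \kappa \beta^T = 0.
\end{align}
\end{proposition}
\begin{proof}
Suppose first that there are no conjugate points. By lemma \ref{Equations},
\begin{align*}
\dot y = \langle \dot Y_1, DY_2 \rangle - \langle DY_1, \dot Y_2 \rangle + \langle Y_1, (A - A^T) Y_2 \rangle.
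\end{align*}
In terms of $(Y, \dot Y) \in \nu \oplus \nu$, the bilinear forms $y \pm \dot y$ and the symplectic form on Jacobi fields are therefore given by the matrices
\begin{align*}
\Omega_{\pm} = \begin{pmatrix} \beta - \beta^T \pm (A - A^T) & \alpha \mp \beta^T \\ - \alpha^T \pm \beta & \pm \kappa \end{pmatrix}
\quad \text{ and } \quad
\Omega_0 = \begin{pmatrix} 0 & 1 \\ -1 & 0 \end{pmatrix}.
\end{align*}
Let $\Phi_t$ be the map $(Y(0), \dot Y(0)) \mapsto (Y(t), \dot Y(t))$. It is symplectic, and lemma \ref{TwoForm} says that $\Phi_t^T \Omega_{\pm}(t) \Phi_t = e^{\pm t} \Omega_{\pm}(0)$. Consequently $\Xi_{\pm} = \Omega_{\pm} \Omega_0^{-1} \Omega_{\pm}$ satisfies
\begin{align*}
\Phi_t^T \, \Xi_{\pm}(t) \, \Phi_t = e^{\pm 2t} \, \Xi_{\pm}(0).
\end{align*}
If $v$ is recurrent, then $\Xi_{\pm}(t_j)$ is bounded along a sequence $t_j \to \pm \infty$, while $\| \Phi_{t_j} \|^2 = o(e^{2|t_j|})$ by lemma \ref{Growth}. So $\Xi_{\pm}(0)=0$, and by density $\Xi_{\pm}=0$ on $\F$.

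The lower right block of $\Xi_{\pm}$ is
\begin{align*}
\pm \kappa ( \alpha \mp \beta^T ) \pm ( \alpha^T \mp \beta ) \kappa = \pm \left( \alpha^2 - (\alpha^T)^2 \right) - ( \beta \kappa + \kappa \beta^T ).
\end{align*}
Thus $\beta\kappa + \kappa\beta^T = 0$ and $\alpha^2$ is symmetric. Since $1 + \alpha^2$ is also nilpotent, it vanishes.

Now let $n \leq 5$. By proposition \ref{Structure} (c), $\alpha$ has no real eigenvalues, so $\dim \nu$ is even. As $\dim \nu \leq n-2$, we may assume $\dim \nu = 2$. Then $\tr \alpha = 0$ implies that $\alpha^2$ is a multiple of the identity, and hence $\alpha^2=-1$. Finally, on a plane $\beta\kappa + \kappa\beta^T = (\tr \beta) \kappa$, and $\tr \beta = - \tr \dot\alpha = 0$.
\end{proof}

\section{Reduction of the holonomy}
\label{SectionHolonomy}

In this section we assume \eqref{Integrability} and prove that $\beta=0$. The argument is local. We extend $g$, $\nabla$, $R$ and $P$ complex multilinearly, and $\perp$ refers to the complex bilinear form $\langle \cdot, \cdot \rangle$.

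Fix a point of $\F$ and a small neighborhood $\F_0$ which fibers over an open set $M_0 \subset M$ with connected fibers. For $x \in M_0$ consider the connected submanifold
\begin{align*}
\Z_x = \left\lbrace c(v+iw) \ \vert \ c>0, \ (v,w) \in \F_0, \ v \in T_xM \right\rbrace \subset T_x^{\C}M.
\end{align*}
By proposition \ref{Structure} (a), its tangent space at $z = c(v+iw)$ is
\begin{align}
\label{TangentSpace}
T_z = \C z \oplus ( \E(v) \cap w^{\perp} )^{\C} \oplus \nu_{-}, \quad \text{ where } \quad \nu_{-} = \lbrace \eta + i \alpha \eta \ \vert \ \eta \in \nu \rbrace.
\end{align}
Since $\alpha^2=-1$, we have $\nu_- = \ker (\alpha + i) = \im (\alpha - i) \subset \nu^{\C}$. Thus all tangent spaces are complex, and $\Z_x$ is a complex submanifold.

For a real vector $X \in T_xM$ and a local section $z$ of $\Z$ let $b_z(X)$ be the class of $\nabla_X z$ in $T_x^{\C}M / T_z$. It depends only on $X$ and $z(x)$. We extend $b_z$ complex linearly. Choosing $c$ constant and $v$ parallel in the direction $X$, we see that
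\begin{align}
\label{bAndBeta}
b_z(X) = ic \, \beta (X^{\nu}) \mod T_z.
\end{align}
In particular $b_z(z) = b_z(\bar z) = 0$. As $\nu_-$ contains no nonzero real vector, $b=0$ is equivalent to $\beta = 0$. This condition says that the cone $\Z$ is parallel.

Let $\Lambda_x \subset T_x^{\C}M$ be the complex span of $\Z_x$. Note that it contains all $T_z$.

\begin{lemma}
\label{Polarization}
If $z \in \Z_x$ and $X \in \overline{\Lambda}_x$, then $b_z(X)=0$ and $P(z,X)z=0$.
\end{lemma}
\begin{proof}
Parallel transport along a curve through $x$ turns $\Z$ into a smooth family of complex submanifolds of $T_x^{\C}M$. Locally these are graphs of holomorphic maps, and the derivative with respect to the parameter is again holomorphic. So for fixed $X$ the map $z \mapsto b_z(X)$ is a holomorphic section of the normal bundle of $\Z_x$.

Therefore $b_z(\bar{z}')$ and $P(z, \bar{z}')z$ are holomorphic in $z \in \Z_x$ and antiholomorphic in $z' \in \Z_x$. Both vanish for $z'=z$, by \eqref{bAndBeta} and \eqref{ZeroPlane}. Comparing power series in $z$ and $\bar z'$ shows that they vanish near the diagonal, and hence on the connected manifold $\Z_x \times \Z_x$. The claim follows by linearity.
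\end{proof}

This will suffice for $r \geq 2$. For $r=1$ we also need the second equation in \eqref{Integrability}.

\begin{lemma}
\label{Symmetry}
If $r=1$, then $\langle b_z(\zeta), \zeta' \rangle$ is symmetric in $\zeta, \zeta' \in T_z^{\perp}$.
\end{lemma}
\begin{proof}
We have $T_z^{\perp} = \C z \oplus \ker (\alpha^T - i)$. By \eqref{bAndBeta} the summand $\C z$ does not contribute. So it suffices to show that $\langle \beta\zeta, \zeta' \rangle$ is symmetric on $\ker (\alpha^T - i)$. On this space $\kappa = \alpha - i$, and thus
\begin{align*}
\zeta = \frac{i}{2} \kappa \zeta - \frac{i}{2} (\alpha + i) \zeta.
\end{align*}
Differentiating $\alpha^2=-1$ shows that $\beta = -\dot\alpha$ anticommutes with $\alpha$. Hence $\beta(\alpha+i)\zeta = -(\alpha - i)\beta\zeta$ is orthogonal to $\zeta'$, and $\langle \beta\zeta, \zeta' \rangle = \frac{i}{2} \langle \beta\kappa\zeta, \zeta' \rangle$. By \eqref{Integrability}, $\beta\kappa$ is symmetric.
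\end{proof}

We will twice use that a trilinear form vanishes if it is symmetric in one pair of its arguments and skew-symmetric in another.

\begin{lemma}
\label{RankOneCase}
Suppose that $r=1$ and that $\Lambda$ has constant rank less than $n$ on an open set. Then on this set $\Lambda$ is isotropic, has rank $\frac{n}{2}$ and is parallel.
\end{lemma}
\begin{proof}
The bundle $\Lambda$ is smooth, as it is locally spanned by sections of $\Z$. For a section $\lambda$ of $\Lambda$ let $\tau(X,\lambda)$ be the class of $\nabla_X \lambda$ modulo $\Lambda$. This defines a complex bilinear tensor, and $\tau(X,z) = b_z(X)$ modulo $\Lambda$ for $z \in \Z$. Since $\Z$ spans $\Lambda$, equation \eqref{bAndBeta} and lemmas \ref{Polarization} and \ref{Symmetry} give
\begin{align}
\label{Tau1}
\tau(z,z) & = 0 \ \text{ for } z \in \Z, \qquad \tau(X, \cdot) = 0 \ \text{ for } X \in \overline\Lambda, \\
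\label{Tau2}
\langle \tau(\ell,\lambda), \ell' \rangle & = \langle \tau(\ell',\lambda), \ell \rangle \ \text{ for } \ell, \ell' \in \Lambda^{\perp}, \ \lambda \in \Lambda.
\end{align}
By conjugation, $\nabla_X$ preserves $\overline\Lambda$ for $X \in \Lambda$.

As $r=1$, \eqref{TangentSpace} shows that $T_z \oplus \overline{T}_z = T^{\C}M$. In particular $\Lambda + \overline\Lambda = T^{\C}M$, so $\D = \Lambda \cap \overline\Lambda$ is a smooth bundle. It is invariant under conjugation, and thus $\langle \cdot, \cdot \rangle$ is nondegenerate on $\D$. With $\Lambda_1 = \Lambda \cap \D^{\perp} \neq 0$ we have
\begin{align*}
\Lambda = \D \oplus \Lambda_1, \qquad T^{\C}M = \D \oplus \Lambda_1 \oplus \overline\Lambda_1.
\end{align*}
Fix $x$ and write $z = z_0 + z_1 \in \D \oplus \Lambda_1$ for $z \in \Z_x$. Since $T_z + \overline\Lambda = T^{\C}M$, the map $z \mapsto z_1$ is a submersion. The kernel of its differential is $N_z = T_z \cap \D$, and
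\begin{align*}
\dim N_z = \frac{n}{2} - \dim \Lambda_1 = \frac{1}{2} \dim \D.
\end{align*}
From now on we consider the dense set of $z \in \Z_x$ with $z_1 \neq 0$, that is, $z \notin \overline\Lambda$. \vspace{2mm}

\textit{Step 1. The space $N_z$ is maximal isotropic in $\D$ and equals $K_z = \lbrace e \in \D \ \vert \ \tau(z,e)=0 \rbrace$.}

Let $\eta \in N_z$. Differentiating $\tau(z,z)=0$ in the direction $\eta$ and using $\tau(\eta, \cdot)=0$ shows that $\eta \in K_z$.

Next, we claim that $R(z,e)e' \in \overline\Lambda$ for $e \in K_z$ and $e' \in \D$. Extend $z$ to a section of $\Lambda$ and $e,e'$ to sections of $\D$. Then $\nabla_z$ and $\nabla_e$ preserve $\overline\Lambda$. At $x$ we have $[z,e] = \nabla_z e - \nabla_e z \in \Lambda$, because $e \in K_z$ and $e \in \overline\Lambda$. So $\nabla_{[z,e]} e' \in \overline\Lambda$ as well, and the claim follows. Consequently
\begin{align*}
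P(z,e)e' = \langle e,e' \rangle z \mod \overline\Lambda \quad \text{ for } e \in K_z, \ e' \in \D.
\end{align*}

Fix $e \in K_z$ and differentiate the identity $P(z,e)z=0$ of lemma \ref{Polarization} in the direction $\eta \in N_z$. This gives $P(\eta,e)z + P(z,e)\eta = 0$, or by the Bianchi identity
\begin{align*}
2 P(z,e)\eta = P(z,\eta)e.
\end{align*}
Reducing modulo $\overline\Lambda$ we find that $\langle e, \eta \rangle z \in \overline\Lambda$, and hence $\langle e,\eta \rangle = 0$. Thus $N_z \subset K_z \subset N_z^{\perp} \cap \D$. The outer two spaces have the same dimension. \vspace{2mm}

\textit{Step 2. We have $z_0 \in N_z$ and $\Lambda^{\perp} = \Lambda_1$.}

Differentiating $\langle z,z \rangle = 0$ shows that $z_0 \perp N_z$. By step 1, $z_0 \in N_z$ and $\langle z_0, z_0 \rangle = 0$. Therefore $\langle z_1, z_1 \rangle = 0$. As $z_1$ ranges over an open set, $\Lambda_1$ is isotropic. So $\Lambda_1 \subset \Lambda^{\perp}$, and the dimensions agree. \vspace{2mm}

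\textit{Step 3. We have $\D = 0$.}

Define $\phi \colon \Lambda_1 \times \Lambda_1 \to \D$ by
\begin{align*}
\langle \phi(\ell,\ell'), e \rangle = \langle \tau(\ell,e), \ell' \rangle \quad \text{ for } e \in \D.
\end{align*}
By \eqref{Tau2} and step 2, $\phi$ is symmetric. Since $\tau(z, \cdot) = \tau(z_1, \cdot)$, the space $K_z$ is the orthogonal complement of $\phi(z_1, \Lambda_1)$ in $\D$. Step 1 thus gives $\phi(z_1, \Lambda_1) = N_z$. It follows that
\begin{align*}
\langle \phi(\ell,\ell'), \phi(\ell,\ell'') \rangle = 0
\end{align*}
for all $\ell', \ell''$ and all $\ell$ in an open set, and hence for all $\ell \in \Lambda_1$. So $\langle \phi(\ell_1,\ell_2), \phi(\ell_3,\ell_4) \rangle$ is symmetric in $\ell_1, \ell_2$ and skew-symmetric in $\ell_1, \ell_3$, and therefore vanishes.

This shows that the image of $\phi$ spans an isotropic subspace $N \subset \D$. It contains each of the maximal isotropic subspaces $N_z$, so $N_z = N$. By step 2, $\Z_x \subset N \oplus \Lambda_1$. Since $\Z_x$ spans $\Lambda$, we conclude that $\D = N$ is isotropic, and hence zero. \vspace{2mm}

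Thus $\Lambda = \Lambda_1 = \Lambda^{\perp}$. The trilinear form $\langle \tau(\ell,\lambda), \ell' \rangle$ on $\Lambda$ is symmetric in $\ell, \ell'$ by \eqref{Tau2}. It is skew-symmetric in $\lambda, \ell'$ because $\Lambda$ is isotropic and $\nabla$ is metric. So it vanishes, and together with \eqref{Tau1} this gives $\tau = 0$.
\end{proof}

In the situation of lemma \ref{RankOneCase}, the splitting $\Lambda \oplus \overline\Lambda$ defines a local K\"ahler structure.

\begin{proposition}
\label{Parallel}
If \eqref{Integrability} holds on $\F$, then $\beta = 0$ on $\F$.
\end{proposition}
\begin{proof}
At points where $\Lambda_x = T_x^{\C}M$, lemma \ref{Polarization} gives $b=0$.

If $r \geq 2$, this is always the case. Indeed, let $(v,w) \in \F_0$ and choose a unit vector $w' \in \E(v) \cap w^{\perp}$. For small $\theta$, proposition \ref{Structure} (a) shows that $(v \cos\theta + w' \sin\theta, w) \in \F_0$. By \eqref{TangentSpace}, $w' \cos\theta - v \sin\theta \in \Lambda_x$. Hence $v \in \Lambda_x$, and $v$ ranges over an open subset of the unit sphere.

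Let $r=1$. The rank of $\Lambda$ is lower semicontinuous, so it is locally constant on an open and dense subset of $M_0$. Where it is less than $n$, lemma \ref{RankOneCase} shows that $T_z = \Lambda$ and $b_z = \tau(\cdot,z) = 0$. By continuity, $b=0$ on all of $M_0$.
\end{proof}

\section{Proofs of the main Theorems}
\label{SectionProofs}

It remains to evaluate the curvature identity imposed by the parallel cone. \vspace{2mm}

\textit{Proof of Theorem \ref{MainTheorem}}. By propositions \ref{ComplexStructure} and \ref{Parallel} we have $\alpha^2 = -1$ and $\dot\alpha = -\beta = 0$ on $\F$. So \eqref{MainODE} reduces to the pointwise identity
\begin{align*}
3 \alpha p - p \alpha - 2 \alpha^T p = 3 \alpha.
\end{align*}
We differentiate it along the flow. With the symmetric operators $q = \dot p$ and $\sigma = \alpha + \alpha^T$ the result is
\begin{align*}
[\sigma, q] + 5 \kappa q - q \kappa = 0.
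\end{align*}
The symmetric part of this equation is $[\kappa,q]=0$. Hence $\kappa q$ is skew-symmetric and $4 \kappa q = - [\sigma,q]$. It follows that
\begin{align*}
4 |\kappa q|^2 = \tr \left( [\sigma,q] \kappa q \right) = \tr \left( \sigma [q, \kappa q] \right) = 0.
\end{align*}
Furthermore, $\kappa$ is invertible. Indeed, if $\alpha \eta = \alpha^T \eta$, then $|\alpha\eta|^2 = \langle \alpha^2 \eta, \eta \rangle = - |\eta|^2$. Thus $q=0$.

Since $P_v$ vanishes on $\E$, this shows that $(\nabla_v R)(\cdot,v)v = 0$ for all $v \in \Oo$, and by density for all $v \in SM$. So along every geodesic the Jacobi equation has constant coefficients in a parallel frame. The local geodesic symmetries are therefore isometries, and $(M,g)$ is locally symmetric.

Let $\mathfrak{a}$ be the tangent space of a maximal flat in the universal cover. For $v \in \mathfrak{a}$ the eigenvalues of $R(\cdot,v)v$ are of the form $\pm \mu(v)^2$, where $\mu$ belongs to a finite set of linear forms on $\mathfrak{a}$. By lemma \ref{Distribution}, $-1$ is an eigenvalue for every unit vector $v \in \mathfrak{a}$. This forces $\dim \mathfrak{a} = 1$. So the universal cover is a symmetric space of rank one and noncompact type. $\hfill \Box$

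\vspace{2mm}

The corollary follows because nonpositively curved manifolds have no conjugate points. \vspace{2mm}

\textit{Proof of Theorem \ref{MainTheoremLowDimensions}}. For $n \leq 5$, proposition \ref{ComplexStructure} holds without an assumption on conjugate points. The proof of Theorem \ref{MainTheorem} therefore shows that the universal cover is a symmetric space of negative curvature. In these dimensions the only such spaces are the real hyperbolic spaces and the complex hyperbolic plane. $\hfill \Box$

\end{document}
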